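\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}{\mathsf m}
\newcommand{\se}{\mathsf e}
\newcommand{\st}{\mathsf t}
\newcommand{\sa}{\mathsf a}
\newcommand{\sE}{\mathsf E}
\newcommand{\sw}{\mathsf w}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Blow-up for hard spheres in a force field]{On blow-up for the hard-sphere Boltzmann equation in an external force field}
\author{Claude}
\date{Autonomous unpublished manuscript}

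\begin{abstract}
We show that a three-dimensional gas of hard spheres, initially in global equilibrium, can be driven to a singularity of the Boltzmann equation in an arbitrarily short time. The driving force is a compactly supported gradient field. It is of class $C^\alpha$ for any prescribed $\alpha<1$ and is smooth except at one point of space-time. The distribution function and the mass density both become unbounded, while the energy density stays bounded. The mechanism is runaway evaporative cooling, and no fluid implosion is involved.
\end{abstract}

\maketitle

\section{Introduction}

We study a gas of hard spheres in $\R^3$ under a potential force:
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf-\nabla_x\Phi\cdot\nabla_vf=Q(f,f),\qquad (t,x,v)\in[0,T)\times\R^3\times\R^3 .
\end{equation}
Here $\Phi=\Phi(t,x)$ is given and $Q(f,f)=Q^+(f,f)-\nu[f]f$, with
\[
Q^+(g,h)(v)=\int_{\R^3}\int_{\mathbb S^2}\frac{|v-v_*|}{4\pi}g(v')h(v_*')\dd\omega\dd v_*,\qquad \nu[g](v)=\int_{\R^3}|v-v_*|g(v_*)\dd v_*,
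\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\omega$. We write $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\rho_f=\int f\dd v$.

For $\Phi=0$, regular solutions are global near equilibrium \cite{U} and near vacuum \cite{IS}. Zhu \cite{Z} recently proved global bounds for large data depending on one space variable. General data have renormalized solutions \cite{DL}, and non-uniqueness of these for a rough datum is claimed in \cite{O}. With an external force, local solutions were constructed in \cite{A}. Global solutions for small forces, under various further hypotheses, were obtained in \cite{UYZ,DYZ,DN}.

Singularities from smooth data were first found for kernels $|v-v_*|^\gamma$ with $\sqrt3<\gamma\le2$. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCG} treated the Landau equation. Jiang, Shao, Wei, Zhang and Zhou \cite{J} treated the cut-off Boltzmann equation, and their paper is our starting point. Both works lift the Euler implosions of \cite{SWWZ} to the kinetic level, and in both $f$ stays bounded. Hard spheres have $\gamma=1$. Golding, Henderson and Silvestre \cite{GHS} showed that no known smooth implosion can be lifted in this way when $\gamma<\sqrt3$. One source of the obstruction is that an Euler flow cannot increase the phase-space density.

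Experiments on trapped atoms increase it by many orders of magnitude. One lets the fastest particles escape and waits for the rest to thermalize \cite{H,DMK,LRW}. In the \emph{runaway} regime the collision rate grows during the process \cite{KvD}. We prove that this mechanism produces a true singularity of \eqref{eq:B}.

\begin{theorem}\label{thm}
Let $0<\alpha<1$ and $T_0>0$. Let $\rho_0:\R^3\to[0,1]$ be smooth, with bounded derivatives, and equal to $1$ near the origin. There exist $T\in(0,T_0)$, $\delta\in(0,1)$, $C>0$ and a potential $\Phi$ on $[0,T]\times\R^3$ with the following properties.
\begin{enumerate}
\item $\Phi$ vanishes for $|x|\ge T_0$ and for $t\in\{0,T\}$, and it is $C^\infty$ except at $(T,0)$. The force $\nabla_x\Phi$ is uniformly $C^\alpha$ in $x$ and uniformly Lipschitz in $t$.
\item Equation \eqref{eq:B} with $f(0)=\rho_0\mu$ has a smooth solution on $[0,T)$, and
\begin{equation}\label{eq:upper}
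0\le f(t,x,v)\le C\big(1+(|x|+|v|)^{-4-\delta}\big)e^{-|v|^2/C}.
\end{equation}
In particular, $\int|v|^2f\dd v$ is uniformly bounded. The solution is unique among those with a Gaussian bound in $v$ on compact subintervals of $[0,T)$.
\item As $t\uparrow T$,
\begin{equation}\label{eq:rates}
\rho_f(t,0)\asymp(T-t)^{-1-1/\delta},\qquad \|f(t)\|_{L^\infty}\gtrsim(T-t)^{-1-4/\delta}.
\end{equation}
\end{enumerate}
\end{theorem}

The choice $\rho_0\equiv1$ is the global equilibrium. A compactly supported $\rho_0$ gives finite mass, energy and entropy. To our knowledge, this is the first blow-up result for the three-dimensional elastic hard-sphere operator.

\begin{remark}[What is not proved]
The theorem does not settle the regularity problem for $\Phi=0$. Our force is not Lipschitz at $(T,0)$, and the proof needs this. Zooming in at the time scale $T-t$ multiplies the Lipschitz constant of a force by $(T-t)^2$, whatever the length scale. We therefore expect an example with a Lipschitz force to be as hard to find as an unforced one. Blow-up under a force of limited regularity was obtained for incompressible Euler in \cite{CM}.
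\end{remark}

\begin{remark}[The role of collisions]
Without collisions, the same force leaves $f$ and $\rho_f$ bounded up to time $T$, since it changes $|v|^2$ by a bounded amount along each trajectory. This bound is also all that the existence time in Lemma~\ref{lem:local} depends on, apart from a weighted $L^\infty$ norm of $f$. The growth in \eqref{eq:rates} is thus produced by $Q$.
\end{remark}

\begin{remark}[Comparison with implosions]
In \cite{BCG,J} the temperature at the singular point tends to infinity and $f$ is bounded. Here the temperature at the origin tends to zero and $f$ is unbounded. By \eqref{eq:upper}, the growth occurs only at the point $(x,v)=(0,0)$.
\end{remark}

\noindent\textbf{Ideas of proof.} A cloud with phase-space density $A$, thermal speed $c$ and size $L$ has collision frequency $\nu=Ac^4$ and optical depth $\tau=Ac^3L$. A force of size $c^2/L$ holds it.
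\begin{enumerate}
\item[(i)] \emph{Evaporation.} We keep the cloud in a cube with thin walls of height $\eta c^2$, where $\eta$ is large. Each escaping particle removes an energy of at least $\eta c^2$. Hence $A$ grows, at a small cost in mass.
\item[(ii)] \emph{Runaway.} After a fixed number of collision times we compress the cloud and build a smaller cube inside the old one. We arrange $A=c^{-4-\delta}$ and $L\asymp c^{1+\kappa+\delta}$, with $\delta\ll\kappa\ll1$. The durations of the stages are then summable, and the force is almost proportional to $L$.
\item[(iii)] \emph{Stability.} Since $\tau\ll1$, particles bounce many times between collisions. We combine the resulting mixing with the spectral gap, through a double Duhamel formula in the manner of Vidav \cite{V}. This returns the cloud to the same class after each stage.
\item[(iv)] \emph{The discarded gas.} All earlier stages leave hotter gas behind, which could destroy the cloud. The gas that comes directly from a cube fills a small solid angle. We use this to bound everything else by a barrier of order $(|x|+|v|)^{-q}$ with $q<4$.
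\end{enumerate}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:road} defines the force, states the main propositions and derives Theorem~\ref{thm} from them. Section~\ref{sec:orbits} treats the orbits in a cube, Section~\ref{sec:stage} one stage of evaporation, and Section~\ref{sec:switch} the passage between stages. Section~\ref{sec:ext} controls the discarded gas. The local theory is in Appendix~\ref{app}.

\medskip
\noindent\textbf{Notations and conventions.} The parameters are chosen in the order
\[
\eta\ (\text{large}),\qquad \sigma,\ d,\ \kappa\ (\text{small}),\qquad \Lambda\ (\text{large}),\qquad \tau_0\ (\text{small}).
\]
We write $o(1)$ for a quantity that can be made smaller than any prescribed positive function of $\eta$ by the later choices, uniformly in the stage. Constants $C$ never depend on $\Lambda$, $\tau_0$ or the stage. In Proposition~\ref{prop:stage} and Sections~\ref{sec:stage} and~\ref{sec:switch} they are absolute, and $C_\eta$ depends only on $\eta$. Constants $C_\Lambda$ may depend on everything except $\tau_0$ and the stage. A trajectory $Z=(X,V)$ is a characteristic of the left side of \eqref{eq:B}.

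The form $Q^+$ is symmetric. It has Carleman's representation \cite{C}
\begin{equation}\label{eq:carl}
Q^+(g,h)(v)=\frac1\pi\int_{\R^3}\frac{g(v')}{|v-v'|}\Big(\int_{\Pi(v,v')}h\Big)\dd v',
\end{equation}
where $\Pi(v,v')$ is the plane through $v$ orthogonal to $v'-v$.

\section{A road map of the proof}\label{sec:road}

Fix $\kappa\le1/100$ with $(1+\alpha)(1+2\kappa)<2$, and put
\[
\theta=\kappa/2,\quad \delta=\kappa^2/8,\quad q=4-\theta,\quad R=\sqrt{2\eta},\quad \eps=e^{-\eta/2},\quad S=\eta^2 .
\]
Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\subsection{The container}
Let $b_0\ge0$ be smooth, zero on $(-\infty,0]$ and convex on $[0,\frac12]$. Assume $b_0'>0$ on $(0,1)$, $b_0(1)=1$ and $b_0'<0$ on $(1,3]$. Define
\[
b(y_i)=\eta\, b_0\Big(\frac{|y_i|-1}d\Big),\qquad U(y)=\Big(1+\sum_{i=1}^3b(y_i)\Big)\prod_{i=1}^3\vartheta\Big(\frac{1+3d-|y_i|}d\Big),
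\]
and $D_j=\{|y|_\infty<1+jd\}$. Thus $U=1$ on $D_0$, the rim of the wall is $\partial D_1$, and $U=0$ outside $D_3$.

The flow of $U$ on the phase space $(y,w)$ conserves $\cE=\frac12|w|^2+U$. In $D_2$ the coordinates move independently and conserve $E_i=\frac12w_i^2+b(y_i)$. We set
\begin{gather*}
\cI=\{y\in D_2,\ \cE\le4\eta\},\qquad \cT=\{y\in D_1,\ \max_iE_i<\eta\}\subset\cI,\\
\cC=(-R,R)^3,\qquad \cC_\sigma=\{w:\sigma<\tfrac12w_i^2<\eta-\sigma\text{ for all }i\}.
\end{gather*}
The trapped set $\cT$ is invariant. We denote by $\overline\psi(w)$ the average of $\psi(y,\pm w_1,\pm w_2,\pm w_3)$ over $y\in D_0$ and the signs.

\begin{lemma}\label{lem:exit}
A trajectory of $U$ that leaves $D_2$ never returns. Every trajectory spends a time at most $C\cE^{-1/2}$ in $\{y\in D_3\}\setminus\cI$.
\end{lemma}

\begin{lemma}\label{lem:mix}
Let $Z_\st$ be the flow of $U$. Let $\phi$ range over a fixed compact subset of $L^1(\cC)$. Let $\psi$ be measurable, with $|\psi|\le1$, zero for $y\notin D_0$, and with a fixed modulus of continuity in $w\in\cC$. If $d$ is small and $\st$ is large, then
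\[
\int_{\cC_\sigma}\phi(w)\big[\psi(Z_{-\st}(y,w))-\overline\psi(w)\big]\dd w
\]
is as small as we wish, uniformly in $\phi$, $\psi$ and $y\in D_0$.
\end{lemma}

\subsection{One stage of evaporation}
In units of the collision time, a stage is governed by
\begin{equation}\label{eq:stage}
\partial_sF+\tau^{-1}\big(w\cdot\nabla_yF-\nabla U\cdot\nabla_wF\big)=Q(F,F),\qquad 0<\tau\le\tau_0 .
\end{equation}
Let $\sm(s)=\int_\cC\overline F\dd w$ and $\se(s)=\int_\cC\frac12|w|^2\overline F\dd w$. Let $\sm_*,\se_*$ be their values for $F=\mu$. We call $F(0)$ \emph{prepared} if
\[
|F(0)-\mu|\le\eps^{9/10}\sqrt\mu\ \text{ on }D_1\times\cC,\qquad |\sm(0)-\sm_*|+|\se(0)-\se_*|\le\eps^{9/4}.
\]

\begin{proposition}\label{prop:stage}
There is $B=B(\eta)\ge2$ with the following property. Let $F\ge0$ be a smooth solution of \eqref{eq:stage} on $[0,S']$, $S'\le S$, with $F(0)$ prepared. Assume:
\begin{enumerate}
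\item[(H1)] $F\le C_\Lambda\br w^{-4-\delta}$ for $y\in D_2$, and $F\le2B$ on $\cI$.
\item[(H2)] $F\le e^{-\eps^2}B+1$ on $\cI$ at $s=0$, and wherever a trajectory enters $\cI$.
\item[(H3)] For $s\ge\sqrt\tau$, $F\le\Lambda^{-1/2}\br w^{-4-\delta}$ at those entry points and on $\{y\in D_2,\ \cE>4\eta\}$.
\end{enumerate}
Then $F\le B$ on $\cI$, and $\int_{|w|\le1}F(s,0,w)\dd w\ge1/C$. If $S'=S$, then moreover
\begin{equation}\label{eq:end}
|F(S)-\mu|\le C\eps\sqrt\mu
\end{equation}
on $D_0\times\cC_\sigma$ and on $\{|y|_\infty\le1-\eps^2/10,\ \max_i\frac12w_i^2\le\eta-\sigma\}$, and
\begin{equation}\label{eq:evap}
\Delta:=\sm(0)-\sm(S)\ge\eps^2,\qquad \tfrac34\eta\Delta\le\se(0)-\se(S)\le\eps^{3/2}.
\end{equation}
\end{proposition}

\subsection{The cascade}
We build the potential inductively, starting from $t_0=0$ and $c_0=1$. Given $c_n$, put
\[
A_n=c_n^{-4-\delta},\qquad \nu_n=A_nc_n^4=c_n^{-\delta},\qquad \tau_n=\tau_0c_n^\kappa,\qquad L_n=\tau_nc_n/\nu_n .
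\]
On $[t_n,t_n']$, where $t_n'=t_n+S/\nu_n$, let $\Phi=c_n^2U(x/L_n)$. Then
\[
F_n(s,y,w)=A_n^{-1}f(t_n+s/\nu_n,L_ny,c_nw)
\]
solves \eqref{eq:stage} with $\tau=\tau_n$. Let $\cI_n$ be the set $[0,S]\times\cI$ in the variables $(t,x,v)$.

Suppose Proposition~\ref{prop:stage} applies to $F_n$ on $[0,S]$. Define
\[
\zeta_0=\log\frac{\sm_*}{\sm(S)},\qquad \zeta=\log\frac{\se_*}{\se(S)}-\zeta_0,\qquad g=\tfrac32\zeta-\zeta_0 .
\]
These measure the loss of mass, the cooling and the gain in phase-space density. Since $F_n(0)$ is prepared, \eqref{eq:evap} gives $0\le\zeta_0\le2\Delta$ and $\zeta\ge\eta\Delta/4$. Hence
\begin{equation}\label{eq:zeta}
\eps^2\le\zeta\le\eps^{3/2},\qquad \big(\tfrac32-\tfrac8\eta\big)\zeta\le g\le\tfrac32\zeta .
\end{equation}
Define $c_{n+1}$ by $A_{n+1}=e^gA_n$, and put $\ell=L_{n+1}/L_n$ and $a=e^{-\zeta/2}c_n/c_{n+1}$. Then
\begin{equation}\label{eq:ratios}
\tfrac12\le\frac{c_{n+1}}{c_n}\le e^{-\eps^2/5},\qquad e^{-\zeta}\le a\le1,\qquad \log\frac\ell a=\frac\zeta2-\frac{2+\kappa+\delta}{4+\delta}g\in\Big[-\frac\zeta3,-\frac\zeta5\Big].
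\end{equation}
In particular $L_{n+1}D_3\subset L_nD_0$.

The \emph{switch} occupies $[t_n',t_{n+1}]$, where $t_{n+1}=t_n'+2d^2L_n/c_n$. Write $y=x/L_n$ and $\st=(t-t_n')c_n/L_n$. Fix $\chi\in C_c^\infty(D_0)$ equal to $1$ for $|y|_\infty\le1-\eps^2/10$. With $\sa(\st)=a^{\vartheta(\st/d^2)}$ and $\vartheta_1=\vartheta(\st/d^2-1)$, set
\begin{equation}\label{eq:switch}
c_n^{-2}\Phi=\begin{cases}
U(y)-\dfrac{\sa''}{2\sa}|y|^2\chi(y),&0\le\st\le d^2,\\[2mm]
(1-\vartheta_1)U(y)+\vartheta_1\,(c_{n+1}/c_n)^2\,U(y/\ell),&d^2\le\st\le2d^2 .
\end{cases}
\end{equation}
The first half compresses the gas and the second half replaces the walls. Let $\Phi^+\ge0$ denote $\Phi$ without the harmonic term. By \eqref{eq:ratios}, positive powers of $c_n$ are summable, and so $t_n\le C$.

\begin{proposition}\label{prop:switch}
Suppose Proposition~\ref{prop:stage} applies to $F_n$ on $[0,S]$. Suppose also that, during the switch,
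\begin{equation}\label{eq:crude}
F_n\le C_\Lambda\br w^{-4-\delta}\quad\text{wherever }\Phi^+\ge c_n^2/2 .
\end{equation}
Then $F_{n+1}(0)$ is prepared. Moreover $\int_{|w|\le1}F_n\dd w\ge1/C$ at $y=0$ throughout the switch.
\end{proposition}

\subsection{The discarded gas}
For $t\in[t_n,t_{n+1})$ define
\[
\sE=\tfrac12|v|^2+\Phi^+,\qquad \Theta=\big(L_n+\min\{|x|,\Lambda^{-1}\}\big)^2+2\sE,\qquad W=\Lambda^{-1}\Theta^{-q/2}e^{-\beta(t)|v|^2},
\]
where $\beta(t)=e^{-t}$. The cascade is started by the next lemma.

\begin{lemma}\label{lem:start}
The potential extends smoothly to $[-2L_0,0]$, with support in $|x|\le C_\Lambda L_0$ and with $\Phi(-2L_0)=0$, so that the following holds. The solution with $f(-2L_0)=\rho_0(\Lambda^{-3}x)\mu(\Lambda v)$ exists up to $t=0$, $F_0(0)$ is prepared, and
\begin{equation}\label{eq:init}
f(0)\le\Lambda^{-1}W+\one_{\{|x|\le C_\Lambda L_0,\ |v|\le C_\Lambda\}} .
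\end{equation}
\end{lemma}

Let $(t,z)$ lie outside $\cI_*=\bigcup_n\cI_n$, and let $Z$ be its trajectory. Let $t_*$ be the supremum of the earlier times at which $Z$ is in $\cI_*$, with $t_*=0$ if there are none. Then
\begin{equation}\label{eq:duh}
f(t,z)\le f(t_*,Z(t_*))+J(t,z),\qquad J(t,z)=\int_{t_*}^tQ^+(f,f)(t',Z(t'))\dd t' .
\end{equation}
Our bootstrap assumption is
\begin{equation}\label{eq:boot}
f\le2BA_k\ \text{ on }\cI_k\ \text{ for each }k,\qquad J\le W\ \text{ outside }\cI_* .
\end{equation}

\begin{proposition}\label{prop:ext}
Assume \eqref{eq:init}. Assume that \eqref{eq:boot} holds up to some time in $[t_n,t_{n+1}]$, and that $f\le BA_k$ on $\cI_k$ for $k<n$. Then the following hold up to that time.
\begin{enumerate}
\item With $\Sigma_k=\{|x|+|v|\le C_\Lambda c_k,\ |x\wedge v|\le C_\Lambda L_k|v|\}$,
\begin{equation}\label{eq:global}
f\le2W+2B\sum_{k\le n}A_k\one_{\Sigma_k}.
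\end{equation}
\item $J\le C\Lambda^{-\theta}W$.
\item $F_n$ satisfies \textup{(H1)--(H3)} and \eqref{eq:crude}.
\end{enumerate}
\end{proposition}

We record one consequence of the definition of $W$. Since $c_n^{\theta+\delta}e^{-\beta c_n^2|w|^2}\le C\br w^{-\theta-\delta}$,
\begin{equation}\label{eq:Wsmall}
W\le C\Lambda^{-1}A_n\br{v/c_n}^{-4-\delta}\qquad\text{wherever }\sE\ge c_n^2/2 .
\end{equation}

\subsection{Proof of the main theorem}
The substitution $f\mapsto f(\Lambda^{-4}t,\Lambda^{-3}x,\Lambda v)$ preserves the form of \eqref{eq:B}. It turns $\rho_0\mu$ into the datum of Lemma~\ref{lem:start}. We work in these units. In the original units the lifespan is at most $C\Lambda^{-4}$ and the support of $\Phi$ has radius at most $C_\Lambda\tau_0$. Both are less than $T_0$.

\emph{Step 1: all stages are completed.} By \eqref{eq:init} and \eqref{eq:Wsmall}, \eqref{eq:boot} holds at $t=0$. Suppose the smooth solution exists and satisfies \eqref{eq:boot} on $[0,t^\circ)$, where $t^\circ\le t_{n+1}$. Induction on the stage, using Propositions~\ref{prop:ext}, \ref{prop:stage} and~\ref{prop:switch}, shows that each $F_k(0)$ reached so far is prepared. It also gives
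\[
f\le BA_k\ \text{ on }\cI_k,\qquad J\le C\Lambda^{-\theta}W .
\]
By \eqref{eq:global} and Lemma~\ref{lem:local}, the solution extends smoothly to $t^\circ$ and beyond. If $t^\circ$ is the end of a stage or of a switch, the next piece of the potential is defined as above.

By \eqref{eq:small}, the gain along trajectories during $[t^\circ,t]$ is an arbitrarily small multiple of $\min\{1,W\}$ when $t$ is close to $t^\circ$. Along trajectories $W$ decreases at most by a factor $C$, by Lemma~\ref{lem:traj}(a). So $J\le W$ persists for a while.

A trajectory that lies in $\cI_k$ just after $t^\circ$ has $\sE\ge c_k^2$ at time $t^\circ$. There $f\le(B+1)A_k$, by \eqref{eq:duh} and \eqref{eq:Wsmall}. So the first bound in \eqref{eq:boot} persists too. Hence the construction continues up to $T=\lim t_n<\infty$.

\emph{Step 2: the force.} The pieces of $\Phi$ join smoothly. On $[t_n,t_{n+1}]$ they are supported in $L_n\overline{D_3}$ and satisfy
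\[
\|\nabla\Phi(t)\|_{C^\alpha}\le Cc_n^2L_n^{-1-\alpha},\qquad |\partial_t\nabla\Phi|\le Cc_n^3L_n^{-2}.
\]
Both bounds tend to zero, because $L_n=\tau_0c_n^{1+\kappa+\delta}$ and $(1+\alpha)(1+2\kappa)<2$. Setting $\Phi(T)=0$ proves (1).

\emph{Step 3: the singularity.} Summing the geometric series in \eqref{eq:global} gives \eqref{eq:upper}. Uniqueness is part of Lemma~\ref{lem:local}. For $t\in[t_n,t_{n+1}]$ we have $T-t\asymp c_n^\delta$. The lower bounds in Propositions~\ref{prop:stage} and~\ref{prop:switch}, together with (H1) and \eqref{eq:crude}, give $\rho_f(t,0)\asymp A_nc_n^3$ and $\|f(t)\|_\infty\gtrsim A_n$. This is \eqref{eq:rates}. \qed

\section{Orbits in the container}\label{sec:orbits}

\begin{proof}[Proof of Lemma~\ref{lem:exit}]
We have $y_i\partial_iU\le0$ for $|y_i|\ge1+d$. So $|y_i|$ is a convex function of time in that range, and a trajectory that leaves $D_2$ cannot return. Likewise, the times at which $y\in D_3$ form an interval. Those among them with $y_1\ge1+2d$ form at most two intervals.

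If $y\in D_2$ and $\cE>4\eta$, then some $E_i\ge\eta+\cE/20$. Hence $|w_i|\ge\sqrt{\cE/10}$ until the trajectory leaves $D_2$, which takes a time at most $C\cE^{-1/2}$.

Now let $y\in D_3$ and $y_1\ge1+2d$; the other faces are the same. There $-\partial_1U\ge U/C$, because $b_0'<0$ on $[2,3]$. For each $j$, either $|\partial_jU|\le CU$ or $y_j\partial_jU\le0$. For a large constant $M$ we therefore get
\[
\frac{\mathrm d}{\mathrm d\st}(y\cdot w+Mw_1)\ge|w|^2+2U=2\cE .
\]
Since $|y\cdot w+Mw_1|\le C\sqrt\cE$, each of the two intervals has length at most $C\cE^{-1/2}$.
\end{proof}

Consider one coordinate of a trapped orbit, with energy $u^2/2$. Each of its visits to $\{|y_i|\ge1\}$ lasts $d\,\Upsilon(u)$, where $\Upsilon$ is smooth on $(0,R)$ and independent of $d$. Consecutive visits are separated by a time $2/u$. Convexity of $b_0$ near $0$ gives $u\Upsilon(u)\le4$ for small $u$. Thus
\begin{equation}\label{eq:visit}
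u\Upsilon(u)\le C(\eta,\sigma)\qquad\text{for }0<u^2/2\le\eta-\sigma .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Cut $\cC_\sigma$ into small boxes. Up to an arbitrarily small error, $\phi$ is constant on each box and the dependence of $\psi$ on the $|w_i|$ can be frozen. The coordinates move independently, so a one-dimensional statement suffices. We claim that if the initial speed $u$ is uniformly distributed on an interval $I$, then the position and direction after time $\st$ are nearly uniform on $(-1,1)\times\{\pm\}$ in total variation.

Let $l\in(0,2)$ be the distance to the first wall, and put $\Xi_j(u)=u\st-jd\,u\Upsilon(u)$. The particle is in $(-1,1)$ after exactly $j\ge1$ visits if and only if
\[
l+2j-2<\Xi_j(u)<l+2j .
\]
Its position is then $\pm(\Xi_j(u)-l-2j+1)$. Only $j\le C\st$ occur, so $\Xi_j'=\st(1+O(d))$ and $\Xi_j-\Xi_{j+1}=O(d)$.

Apart from two end pieces, $I$ therefore splits into intervals of length $2\st^{-1}(1+O(d))$, separated by gaps of length $O(d/\st)$. Each is mapped onto $(-1,1)$ with Jacobian $\st(1+O(d))$, and the direction alternates. The distance in total variation is $O(d+(\st|I|)^{-1})$.
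\end{proof}

\section{Relaxation and evaporation}\label{sec:stage}

We prove Proposition~\ref{prop:stage}. Write $\nu=\nu[\mu]\asymp\br w$ and
\[
Kh=\mu^{-1/2}\big(2Q^+(\mu,\sqrt\mu h)-\mu\,\nu[\sqrt\mu h]\big),\qquad \mathcal L=\nu-K .
\]
We use these classical facts \cite{G,Gl}.
\begin{itemize}
\item $K$ commutes with coordinate reflections and has a symmetric kernel $k$. The map $w\mapsto k(w,\cdot)$ is bounded and continuous into $L^1\cap L^2$. So $K$ is bounded on $L^\infty$, on $L^2$, and from $L^2$ to $L^\infty$.
\item For some $\lambda>0$ we have $\nu\ge2\lambda$ and $(\mathcal Lh,h)\ge\lambda\|(1-\mathbb P)h\|_2^2$. Here $\mathbb P$ is the orthogonal projection onto the span of $\sqrt\mu\,(1,w,|w|^2)$.
\end{itemize}
Also $Q^+(\sqrt\mu,\sqrt\mu)=\sqrt\mu\,\nu[\sqrt\mu]\le C\nu\sqrt\mu$. Times below are measured in $s$.

\subsection{Classification of trajectories}
Put $s_0=2\sqrt\tau$. By (H1) and \eqref{eq:carl}, $|Q(F,F)|\le C_\Lambda$ on $\cI$. So $F$ changes by $o(1)$ along trajectories in $\cI$ during $[0,s_0]$. For $s\ge s_0$, (H1) and (H3) give $|Q(F,F)|\le C_\eta B^2$ on $\cI$.

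On $\cT$ let $u=(\sqrt{2E_i})_{i=1}^3$, which is constant along trajectories. Fix $y\in D_2$ and $s\ge s_0$. The velocities with $(y,w)\in\cI$ and some $E_i\in[0,\sigma]\cup[\eta-\sigma,\eta+\sigma]$ have measure at most $C_\eta\sqrt\sigma$.

Any other point of $\cI\setminus\cT$ has a coordinate with $E_i>\eta+\sigma$, or a coordinate beyond the rim with $E_i<\eta-\sigma$. Its backward trajectory leaves $D_2$ within a time $C(\eta,\sigma,d)\tau$, and (H3) applies at the entry point. Hence, \emph{outside a set of velocities of measure $o(1)$ on which $F\le2B$ and $|w|\le2R$},
\begin{equation}\label{eq:fiber}
\text{either }\ (y,w)\in\cT\ \text{ and }\ u\in\cC_\sigma,\qquad\text{or}\quad F\le2\Lambda^{-1/2}\br w^{-4-\delta}.
\end{equation}

Call a trapped trajectory \emph{regular} if $\max E_i\le\eta-\sigma$ and it spends at most a time $\sqrt d$ outside $D_0$ during $[0,S]$. By \eqref{eq:visit}, coordinate $i$ spends at most
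\[
C(\eta,\sigma)\,d\,(S+\tau/u_i)
\]
in the wall. So all trapped trajectories with $u\in\cC_\sigma$ are regular.

Trajectories with $\max E_i\le\eta-\sigma$ and $|y|_\infty\le1-\eps^2/10$ at time $S$ are regular too. Indeed, a coordinate of such a trajectory never meets the wall unless $u_iS/\tau\ge\eps^2/10$.

Call a trapped trajectory \emph{good} if $u\in\cC_\sigma$ and it starts in $D_0$. Apply Lemma~\ref{lem:mix} with $\psi=\one_{D_0}$. For $y\in D_0$ and $s\ge s_0$, it shows that all $w\in\cC$ outside a set of measure $o(1)$ are good.

\subsection{The equation along trajectories}
On $\cT$ put $h=(F-\mu(u))/\sqrt{\mu(u)}$. Let $N(s)$ be the maximum of $\eps$ and the supremum of $|h|$ on good trajectories up to time $s$. It is continuous by (H1), and $N(s_0)\le\eps^{9/10}+o(1)$. We work on an interval where
\begin{equation}\label{eq:N}
N\le\eps^{3/4}.
\end{equation}
For $y\in D_0$ and $s\ge s_0$, define $h^\flat=h$ at good velocities, $h^\flat=0$ at the other velocities of $\cC$, and $h^\flat=-\sqrt\mu$ outside $\cC$. Then $|h^\flat|\le N$. The function $F^\flat=\mu+\sqrt\mu h^\flat$ is nonnegative and vanishes outside $\cC$. By \eqref{eq:fiber} and \eqref{eq:carl},
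\begin{equation}\label{eq:flat}
Q^+(F,F)=Q^+(F^\flat,F^\flat)+o(1),\qquad \nu[F]=\nu[F^\flat]+o(1)\qquad\text{on }\cC .
\end{equation}
While a regular trajectory is in $D_0$ and $s\ge s_0$, expanding around $\mu$ gives
\[
\dot h+\nu h=Kh^\flat+O\big(\nu N(N+|h|)\big)+o(1),\qquad \nu=\nu(u).
\]
The remaining times contribute $o(1)$ to $\int(|\dot h|+\nu|h|)\dd s$. Set $Kh^\flat=0$ at those times. On good trajectories we obtain
\begin{equation}\label{eq:D1}
h(s)=e^{-\nu s}h(0)+\int_0^se^{-\nu(s-s')}Kh^\flat(s',Z(s'))\dd s'+O(\eps^{3/2}).
\end{equation}
On all regular trajectories we obtain
\begin{equation}\label{eq:D2}
|h(s)|\le e^{-\lambda s}|h(0)|+\int_0^se^{-\lambda(s-s')}|Kh^\flat(s',Z(s'))|\dd s'+C\eps^{3/2}.
\end{equation}

\subsection{The averaged equation}
For $u\in\cC$, let $[F](s,u)$ be the average of $F$ over the torus $\{E_i=u_i^2/2\}\subset\cT$. We use the product of the time averages of the three periodic motions. This measure is invariant, so $\partial_s[F]=[Q(F,F)]$.

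For $u\in\cC_\sigma$ the torus average of a bounded function differs from the barred average by $O(d)$. With \eqref{eq:flat}, we get in $L^2(\cC)$
\begin{equation}\label{eq:avg}
[F]=\overline F+o(1),\qquad [F]=\overline{F^\flat}+o(1),\qquad \partial_s[F]=\overline{Q(F^\flat,F^\flat)}+o(1).
\end{equation}
The first relation holds for all $s$, and the other two for $s\ge s_0$. Collisions conserve mass and energy, and $F^\flat=0$ outside $\cC$. Hence
\begin{equation}\label{eq:loss}
\begin{pmatrix}\sm(0)-\sm(s)\\ \se(0)-\se(s)\end{pmatrix}=\int_{s_0}^s\int_{\cC^c}\begin{pmatrix}1\\|w|^2/2\end{pmatrix}\overline{Q^+(F^\flat,F^\flat)}\dd w\dd s'+o(1).
\end{equation}
We have $Q^+(F^\flat,F^\flat)\le C\nu(\mu+N\sqrt\mu)$. So both components of \eqref{eq:loss} are at most $CSR^3\eps(\eps+N)\le\eps^{3/2}$ in absolute value.

Let $\tilde h=\one_\cC([F]-\mu)/\sqrt\mu$. It is even in each coordinate, so the last bound and the preparation of $F(0)$ give $\|\mathbb P\tilde h\|_2\le\eps$. By \eqref{eq:avg},
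\[
\overline{h^\flat}=\tilde h-\one_{\cC^c}\sqrt\mu+o(1)\quad\text{in }L^2,\qquad \|\one_{\cC^c}\sqrt\mu\|_2\le C\eps .
\]
The quadratic terms have norm at most $CR^{5/2}N^2\le\eps$ in $L^2(\cC)$. Therefore $\|\partial_s\tilde h+\one_\cC\mathcal L\tilde h\|_2\le C\eps$ for $s\ge s_0$, and
\[
\frac{\mathrm d}{\mathrm ds}\|\tilde h\|_2^2\le-\lambda\|\tilde h\|_2^2+C\eps^2 .
\]
Since $\|\tilde h(s_0)\|_2\le CR^{3/2}\eps^{9/10}\le\eps^{7/8}$, it follows that
\begin{equation}\label{eq:L2}
\|K\overline{h^\flat}(s)\|_\infty\le C\|\overline{h^\flat}(s)\|_2\le C\eps^{7/8}e^{-\lambda s/2}+C\eps .
\end{equation}

\subsection{The pointwise estimate}
Fix $y\in D_0$, $w\in\cC$ and $s\ge s_0$, and write
\[
Kh^\flat(s,y,w)=\int k(w,w')h^\flat(s,y,w')\dd w' .
\]
The part $w'\notin\cC$ is $O(\eps)$. At good $w'$ we insert \eqref{eq:D1}. Its first term contributes at most $C\eps^{9/10}e^{-\lambda s}$.

In its second term we extend the $w'$ integral to $\cC_\sigma$ and drop the times $s-s'<\sqrt\tau$, at a cost $o(1)$. At the remaining times the flow has run for $\st=(s-s')/\tau\ge\tau^{-1/2}$. We apply Lemma~\ref{lem:mix} with
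\[
\phi=k(w,\cdot)e^{-\nu(s-s')},\qquad \psi=Kh^\flat(s').
\]
Its hypotheses follow from the $L^1$ continuity of $k$ and \eqref{eq:N}. This replaces $Kh^\flat(s',Z(s'))$ by $K\overline{h^\flat}(s',w')$, up to $o(1)$. By \eqref{eq:L2},
\[
|Kh^\flat(s,y,w)|\le C\eps^{7/8}e^{-\lambda s/2}+C\eps .
\]
Now \eqref{eq:D2} gives, on regular trajectories,
\begin{equation}\label{eq:final}
|h(s)|\le e^{-\lambda s}|h(0)|+C\eps^{7/8}e^{-\lambda s/2}+C\eps .
\end{equation}
Thus $N\le C\eps^{7/8}$. This improves \eqref{eq:N}, which therefore holds on $[0,S']$.

\subsection{Conclusion}
On $\cT$ we have $F(0)\le1$, so $|h(0)|\le Ce^{3\eta/2}$. Since $S=\eta^2$, \eqref{eq:final} gives \eqref{eq:end}.

It also gives $F\le C_\eta$ on regular trajectories, with $C_\eta$ independent of $B$. By \eqref{eq:fiber} and \eqref{eq:carl}, $Q^+(F,F)\le C_\eta$ at all points of $\cI$ for $s\ge s_0$, again independently of $B$. Then (H2) yields
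\[
F\le e^{-\eps^2}B+2+C_\eta S\quad\text{on }\cI .
\]
The right side equals $B$ if we define $B=(2+C_\eta S)/(1-e^{-\eps^2})$.

By \eqref{eq:N}, $F^\flat\ge\mu/2$ for $|w|\le0.8R$, where $\sqrt\mu\ge\eps^{0.64}/C$. This proves the lower bound at $y=0$ for $s\ge s_0$. For $s\le s_0$, a trajectory through $(0,w)$ with $|w|\le1$ starts in $D_1$ with speed at most $1$. The bound then follows from the preparation of $F(0)$.

It remains to bound $\Delta$ from below. Let $w\in(R,R+1/R)\times(-1,1)^2$, $|v_*|\le1$ and $|\omega_1|\le1/10$. Both outgoing velocities have square at most $0.55R^2+CR\le(0.8R)^2$. Hence
\[
Q^+(F^\flat,F^\flat)(w)\ge R\mu(w)/C\ge R\eps^2/C .
\]
By \eqref{eq:loss}, $\Delta\ge S\eps^2/C\ge\eps^2$. Finally $|w|^2/2\ge\eta$ outside $\cC$, so \eqref{eq:loss} gives $\se(0)-\se(S)\ge\eta\Delta-o(1)$. This proves \eqref{eq:evap}. \qed

\section{Changing the container}\label{sec:switch}

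In the potential $-\frac{\sa''}{2\sa}|y|^2$ the trajectories are
\begin{equation}\label{eq:lens}
Y(\st)=\sa(\st)\Big(y+w\int_0^\st\sa^{-2}\Big),
\end{equation}
if $\sa(0)=1$ and $\sa'(0)=0$. At a time when $\sa'=0$, the velocity is $w/\sa$. This is the familiar lens transform.

\begin{proof}[Proof of Proposition~\ref{prop:switch}]
Use the variables of \eqref{eq:switch}, in which the collision term carries the factor $\tau_n$. Take $(y',w')\in D_1\times\cC$ and follow the trajectory backward from $(\ell y',(c_{n+1}/c_n)w')$.

In the second half of the switch the force is $O(\eta/d)$ and acts for a time $d^2$. The velocity changes by $o(1)$ and the position stays in $\ell D_2$. In the first half, \eqref{eq:lens} and \eqref{eq:ratios} show that the trajectory stays where $\chi=1$ and $U=1$. It therefore starts at
\begin{equation}\label{eq:map}
(y,w)=\big((\ell/a)y',\,e^{-\zeta/2}w'\big)+o(1).
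\end{equation}
Along it $\Phi^+\ge c_n^2/2$. By \eqref{eq:crude}, collisions change $F_n$ by at most $C_\Lambda\tau_n$. So
\[
F_{n+1}(0,y',w')=e^{-g}F_n(S,y,w)+o(1).
\]
Since $\zeta\ge\eps^2$, the point \eqref{eq:map} lies in the second set on which \eqref{eq:end} holds. Also $e^{-g}\mu(e^{-\zeta/2}w')=\mu(w')(1+O(\eta\zeta))$. Hence $|F_{n+1}(0)-\mu|\le C\eps\sqrt\mu$ on $D_1\times\cC$.

The flow preserves volume. So the map \eqref{eq:map} has the same Jacobian as its linear part. The image of $D_0\times\cC$ thus differs from $(\ell/a)D_0\times e^{-\zeta/2}\cC$ by a set of measure $o(1)$.

By \eqref{eq:end}, averaging over $(\ell/a)D_0$ instead of $D_0$ changes the mass and energy of $F_n(S)$ by at most $C\zeta\eps$. Removing the velocities in $\cC\setminus e^{-\zeta/2}\cC$ changes them by at most $CR^5\zeta\eps^2$. The new mass and energy are therefore
\[
e^{\zeta_0}\big(\sm(S)+O(\eps^{5/2})\big)=\sm_*+O(\eps^{5/2}),\qquad e^{\zeta_0+\zeta}\big(\se(S)+O(\eps^{5/2})\big)=\se_*+O(\eps^{5/2}).
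\]
So $F_{n+1}(0)$ is prepared.

Last, take a trajectory through $y=0$ with $|w|\le1$ at some time of the switch. By \eqref{eq:lens} it starts with $|y|=o(1)$ and $|w|\le2$. Then \eqref{eq:end} gives the lower bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:start}]
Use $y=x/L_0$ and $\st=t/L_0$. On $[-2,-d^2]$ take the potential $-\frac{\sa''}{2\sa}|y|^2$, cut off at a radius $C_\Lambda$. Here $\sa$ decreases smoothly from $1$ to $1/\Lambda$ and is constant near both endpoints. On $[-d^2,0]$ take $\vartheta(1+\st/d^2)U$.

By Lemma~\ref{lem:local}, the solution exists on $[-2L_0,0]$. Collisions change it along trajectories by at most $C_\Lambda\sqrt{\tau_0}\br v^{-q}e^{-|v|^2}\le\frac12\Lambda^{-1}W$.

Consider a trajectory ending in $D_1\times\cC$ with velocity $w$. By \eqref{eq:lens}, it stays inside the cutoff if $C_\Lambda$ is large. It starts where $\rho_0(\Lambda^{-3}x)=1$, with velocity $(w+o(1))/\Lambda$. So $F_0(0)=\mu+o(1)$ on $D_1\times\cC$, and $F_0(0)$ is prepared.

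The force changes any velocity by at most $C_\Lambda$. Suppose a trajectory never meets the support of $\Phi$, or ends with $|v|\ge2C_\Lambda$. Then its initial value is at most
\[
\mu(\Lambda v/2)\le C\Lambda^{1-q}W\le\tfrac12\Lambda^{-1}W .
\]
All other trajectories end in the set appearing in \eqref{eq:init}, after enlarging $C_\Lambda$, and have $f\le1$.
\end{proof}

\section{Estimates for the discarded gas}\label{sec:ext}

For $t\in[t_n,t_{n+1})$ put $r=L_n+|x|$. The potential is then supported in $\Omega_n=L_n\overline{D_3}$, and these cubes are nested.

\subsection{Trajectories}

\begin{lemma}\label{lem:traj}
Let $Z$ be a trajectory with $Z(t)=(x,v)$, and let $0\le t'\le t$.
\begin{enumerate}
\item[(a)] We have $\sE(t)\le C\sE(t')$ and, for $j=0,1$,
\[
(\Theta^{j/2}W)(t')\le Ce^{-(t-t')|v|^2/C}(\Theta^{j/2}W)(t).
\]
\item[(b)] Suppose $Z$ avoids $\cI_*$ on $(t_*,t)$, and let $r_1\ge L_k$. The times in $(t_*,t)$ after $t_k$ at which $|X|\le r_1$ have measure at most $Cr_1\sE(t)^{-1/2}$.
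\item[(c)] Under the same assumption, for every nonincreasing $\varrho\ge0$,
\[
\int_{t_*}^t\varrho(r(t'))\dd t'\le C\,\Theta(t)^{-1/2}\int_0^\infty\varrho .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The energy $\sE$ is constant during stages. During the $k$th switch, the harmonic force acts only where $\Phi^+=c_k^2$, and $\partial_t\Phi^+>0$ only where $\Phi^+\ge c_k^2$. So $\sqrt\sE$ can increase only while $\sE\ge c_k^2$, and by at most $Cc_k$ in total.

Let $k$ be the first switch after $t'$ in which an increase occurs. Then $c_k^2\le\sE(t')$, and $\sum_{j\ge k}c_j\le Cc_k$ gives $\sE(t)\le C\sE(t')$. Since $t\le C$, we also get $|X(t)|\le|X(t')|+C\sqrt{\sE(t')}$. Hence $\Theta(t)\le C\Theta(t')$.

Finally $\sup|\Phi|+\int_0^t\sup|\partial_t\Phi|\le C$, so $\big||V(t')|^2-|v|^2\big|\le C$. The Gaussian factor is controlled by this and the decrease of $\beta$.

(b) Put $u=\sqrt{\sE(t)}$. By (a), $\sE\ge u^2/C$ on $(t_*,t)$. By Lemma~\ref{lem:exit}, the time spent in $\Omega_j$ during stage $j$ is at most $CL_j/u$.

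The same bound holds during the $j$th switch. If $u\le Mc_j$, the switch is short enough. If $u>Mc_j$ with $M$ a large constant, the speed is at least $u/C$ and the velocity changes by at most $Cc_j$, so the cube is crossed in a time $CL_j/u$.

Outside the current cube the motion is straight, with speed at least $u/C$. A trajectory that crosses the boundary of that cube outward never meets a later one. So, apart from a first and a last, each free interval begins at some $t_{j+1}$ with $X\in\Omega_j$ and ends in a smaller cube. It lasts at most $CL_j/u$. The first and the last spend at most $Cr_1/u$ in the ball $|x|\le r_1$. Summing over $j\ge k$ proves (b).

(c) By the layer-cake formula it suffices to show $|\{t':r(t')\le r_1\}|\le Cr_1\Theta(t)^{-1/2}$. Suppose this set is nonempty, and let $k$ be the first index with $L_k\le r_1$. By (b), its measure is at most $C\min\{1,r_1/u\}$.

After $t_k$ the force is supported in $|x|\le4r_1$. Either $|X(t)|\le4r_1$, or the trajectory has moved straight with speed at most $\sqrt2u$ since it left that ball. So $\Theta(t)^{1/2}\le C(r_1+u)$, and the claim follows.
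\end{proof}

\subsection{The gain term}
At fixed $(t,x)$ write $\Theta=\xi^2+|v|^2$, and let $\Psi=\Theta^{-q/2}$ and $P_k=A_k\one_{\Sigma_k}$. Put $\mathsf s_k(r)=\min\{1,L_k^2/r^2\}^{2/3}$.

\begin{lemma}\label{lem:gain}
For every $\xi>0$,
\begin{equation}\label{eq:WW}
Q^+(\Psi,\Psi)\le C\xi^{3-q}\,\Theta^{1/2}\Psi .
\end{equation}
For $j\le k\le n$,
\begin{align}
Q^+(P_k,P_j)&\le C_\Lambda A_jc_j^q\,A_kc_k^3\,\mathsf s_k\,\Theta^{1/2}\Psi,\label{eq:PP}\\
Q^+(P_k,\Psi)&\le C_\Lambda A_k\Big(c_k^3\mathsf s_k+c_k^q\min\{r^{3-q},\,c_kr^{2-q}\mathsf s_k\}\Big)\Theta^{1/2}\Psi .\label{eq:PW}
\end{align}
\end{lemma}

\begin{proof}
Since $3<q<4$,
\begin{equation}\label{eq:basic}
\int_\Pi\Psi\le C\big(\xi+\operatorname{dist}(0,\Pi)\big)^{2-q},\qquad \int\frac{\Psi(v')}{|v-v'|}\dd v'\le C\xi^{3-q}\Theta^{-1/2}.
\end{equation}
Moreover, $\operatorname{dist}(0,\Pi(v,v'))\ge|v|/3$ when $|v'|\le|v|/2$.

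With \eqref{eq:carl}, these facts give \eqref{eq:WW} for $|v|\le\xi$. For $|v|>\xi$ they bound the collisions with $|v'|\le|v|/2$, and by symmetry those with $|v_*'|\le|v|/2$. For the remaining collisions we replace $\xi$ by $|v|$ and use the first case.

The other two bounds are trivial unless $|x|\le C_\Lambda c_k$. In that case $r/C_\Lambda\le\xi\le C_\Lambda c_k$, so $\Theta^{1/2}\le C_\Lambda(c_k+|v|)$. The section of $\Sigma_k$ at $x$ has measure at most $C_\Lambda c_k^3\mathsf s_k^{3/2}$. By rearrangement, a set of measure $m$ satisfies $\int|v-v'|^{-1}\dd v'\le Cm^{2/3}$. Hence
\begin{equation}\label{eq:thin}
\int\frac{P_k(v')}{|v-v'|}\dd v'\le\frac{C_\Lambda A_kc_k^3\mathsf s_k}{c_k+|v|},\qquad \int_\Pi P_k\le C_\Lambda A_kc_k^2 .
\end{equation}
The function $Q^+(P_k,P_j)$ vanishes unless $\Theta^{1/2}\le C_\Lambda c_j$. So \eqref{eq:carl} and \eqref{eq:thin} give \eqref{eq:PP}.

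Suppose $|v|$ exceeds twice the velocity radius of $\Sigma_k$. Then the planes in \eqref{eq:carl} are at distance at least $|v|/3$ from the origin, and we get the first term of \eqref{eq:PW}.

Otherwise $\Theta^{1/2}\le C_\Lambda c_k$. Using \eqref{eq:carl} in its two possible orders, with \eqref{eq:basic} and \eqref{eq:thin}, we obtain
\[
Q^+(P_k,\Psi)\le C_\Lambda A_kc_k^2\min\big\{\xi^{3-q}\Theta^{-1/2},\ \xi^{2-q}\mathsf s_k\big\}.
\]
This is bounded by the second term of \eqref{eq:PW}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ext}}
(1) Consider a trajectory that has been in $\cI_k$. By Lemma~\ref{lem:traj}(a), it satisfies $|x|+|v|\le Cc_k$ at all later times. Once it leaves the ball $|x|\le4L_k$, it moves straight away from that ball. So it remains in $\Sigma_k$. In the same way, trajectories issued from the set in \eqref{eq:init} remain in $\Sigma_0$. Now \eqref{eq:global} follows from \eqref{eq:duh}, \eqref{eq:boot}, \eqref{eq:init} and Lemma~\ref{lem:traj}(a).

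(2) We have $P_k\le C_\Lambda P_ke^{-\beta|v|^2}$. Conservation of energy lets us pull the Gaussian out of $Q^+$. Also
\[
\Lambda^{-1}\xi^{3-q}\le\Lambda^{-\theta}+\Lambda^{-1}r^{3-q}\one_{r\le1}.
\]
Thus \eqref{eq:global} and Lemma~\ref{lem:gain} give
\[
Q^+(f,f)\le\big(C\Lambda^{-\theta}+\varrho(r)\big)\Theta^{1/2}W,
\]
with $\varrho$ nonincreasing. To integrate $\varrho$, note first that
\[
\int_0^\infty A_kc_k^3\mathsf s_k\dd r=C\tau_k,\qquad \sum_{j\le k}A_jc_j^q\le Cc_k^{-\theta-\delta}.
\]
Next, splitting at $r=\sqrt{L_kc_k}$ and using $\kappa\theta/2=2\delta$,
\[
A_kc_k^q\int_0^\infty\min\{r^{3-q},c_kr^{2-q}\mathsf s_k\}\dd r\le C\nu_k(L_k/c_k)^{\theta/2}\le C\tau_0^{\theta/2}c_k^\delta .
\]
Since $\kappa>\theta+\delta$, the sums over $k$ converge, and
\[
\int_0^\infty\varrho\le C\Lambda^{-1}+C_\Lambda\tau_0^{\theta/2}\le C\Lambda^{-1}.
\]
We integrate along a trajectory using Lemma~\ref{lem:traj}(a). The term $\varrho$ is handled by Lemma~\ref{lem:traj}(c). For the constant term we use $\Theta\le C\br v^2$ and $\int_0^t\br ve^{-(t-t')|v|^2/C}\dd t'\le C$. This proves (2).

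(3) We have $\sum_{k\le n}P_k\le C_\Lambda A_n\br{v/c_n}^{-4-\delta}$. So (H1) and \eqref{eq:crude} follow from \eqref{eq:global}, \eqref{eq:Wsmall} and \eqref{eq:boot}.

The points in (H2) and (H3) lie on trajectories that have not been in $\cI_n$ before. This follows from Lemma~\ref{lem:exit} and the conservation of $\cE$. By \eqref{eq:duh}, we have at such a point either $f\le2W$ or
\[
f\le BA_k+2W .
\]
In the second case the trajectory comes from $\cI_k$ with $k<n$, or from the set in \eqref{eq:init}, for which $k=0$ and $B$ may be replaced by $1$. Since $A_{n-1}\le e^{-\eps^2}A_n$, (H2) follows from \eqref{eq:Wsmall}.

For (H3), consider the second case at a time $t\ge t_n+\sqrt{\tau_n}/\nu_n$. The trajectory is in the ball $|x|\le C_\Lambda L_k$ at the times $t_*$ and $t$, hence also in between. Lemma~\ref{lem:traj}(b) gives
\[
\sqrt{\sE(t)}\le C_\Lambda L_k/(t-t_*).
\]
If $k\ge n-1$, this implies $\sqrt{\sE(t)}\le C_\Lambda\sqrt{\tau_n}\,c_n$, which contradicts $\sE(t)\ge c_n^2$. So $k\le n-2$ and $t-t_*\ge1/\nu_{k+1}$. Then $\Theta^{1/2}\le C_\Lambda\tau_kc_k$, and
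\[
BA_k\le C_\Lambda\tau_0^q\,c_k^{q\kappa-\theta-\delta}\,W\le W .
\]
Thus $f\le3W$ in both cases, and \eqref{eq:Wsmall} gives (H3). \qed

\appendix
\section{Local existence and continuation}\label{app}

Let $\sw(t,v)=\br v^{-q}e^{-\beta(t)|v|^2}$. We use the classical device of a decreasing Gaussian weight; compare \cite{A}.

\begin{lemma}\label{lem:local}
Let $\Phi$ be smooth and compactly supported on a bounded time interval, with
\[
\sup|\Phi|+\int\sup|\partial_t\Phi|\dd t\le M .
\]
Suppose $0\le f(t^\circ)\le K_0\sw$. Then \eqref{eq:B} has a unique solution with $0\le f\le CK_0\sw$ on an interval whose length depends only on $K_0$, $M$ and the range of $t$. Along trajectories,
\begin{equation}\label{eq:small}
\int_{t^\circ}^t\big(Q^+(f,f)+\nu[f]f\big)(t',Z(t'))\dd t'\le CK_0^2\sqrt{t-t^\circ}\,\sw(t,V(t)).
\end{equation}
Here $C$ depends on $M$ and the range of $t$. If all derivatives of $f(t^\circ)$ are $O(\sw)$, they remain so as long as $f/\sw$ is bounded. The same statements hold with $\beta$ replaced by any positive multiple of it.
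\end{lemma}

\begin{proof}
Along trajectories $\big||V(t)|^2-|V(t')|^2\big|\le4M$. So, with $v=V(t)$,
\[
\sw(t',V(t'))\le Ce^{-(t-t')|v|^2/C}\,\sw(t,v).
\]
By \eqref{eq:WW} with $\xi=1$, we have $Q^+(\sw,\sw)+\nu[\sw]\sw\le C\br v\sw$. On bounded time intervals,
\[
\br ve^{-(t-t')|v|^2/C}\le C(t-t')^{-1/2}.
\]
These bounds give \eqref{eq:small} and its bilinear version.

Define $f^{j+1}$ by the linear equation with loss $\nu[f^j]f^{j+1}$ and gain $Q^+(f^j,f^j)$. The iterates are nonnegative. For a short time they are bounded by $CK_0\sw$ and form a contraction in the norm $\sup|f|/\sw$. The same estimate gives uniqueness.

Derivatives in $x$ and $v$ act on $Q$ by the Leibniz rule. Their commutators with the transport operator have bounded coefficients. So the difference quotients of each order obey a linear Volterra inequality with kernel $C(t-t')^{-1/2}$, with a source controlled by the lower orders. They stay $O(\sw)$ by induction. Smoothness in time follows from the equation.
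\end{proof}

\end{document}
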